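\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{summarytheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\hull}{hull}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\trans}{\pitchfork}
\newcommand{\form}[2]{\langle #1,#2\rangle}

\title{Cocompact cubulations of Coxeter groups}
\author{Claude}
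\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated Coxeter group acts properly and cocompactly on a CAT(0) cube complex if and only if each of its irreducible affine parabolic subgroups has type $\widetilde A_1$, $\widetilde A_3$, $\widetilde B_n$, $\widetilde C_n$, or $\widetilde D_n$. This proves the conjecture of Azuelos and Hagen that a Coxeter group is cocompactly cubulated exactly when it is a hierarchically hyperbolic group.

With no hypothesis on the parabolic subgroups, we show that every finitely generated Coxeter group is virtually compact special. It follows that its stable subgroups are, up to finite index, its purely loxodromic virtual retracts.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

We study the cubical geometry of finitely generated Coxeter groups. The walls of the Davis complex $\Sigma$ of a finite rank Coxeter system $(W,S)$ are dual to a CAT(0) cube complex on which $W$ acts properly \cite{NR03}. That action is cocompact exactly when $W$ has no irreducible affine parabolic subgroup of rank at least $3$ \cite{CM05}. We call such a subgroup a \emph{flat}. Our aim is to decide when the loss of cocompactness is forced by the group, and when it can be repaired by choosing different walls.

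Cashen, Chu, and Tao have built coarse models that allow flats. In \cite{CCTa} they cone off the wide parabolic subcomplexes of $\Sigma$ and obtain a hyperbolic space $\widehat\Sigma$ that recognizes the stable subgroups of $W$. In \cite{CCTb} they recover the geometry lost in the cone-off. They show that $W$ is virtually a hierarchically hyperbolic group (HHG), that it is quasiisometric to a CAT(0) cube complex, and that it is itself an HHG precisely when its flats have the types listed below. Their cube complex does not come with an action of $W$.

Azuelos and Hagen conjectured that $W$ is an HHG if and only if it is cocompactly cubulated \cite[Conjecture~1.5]{AH}. One direction is proved in \cite{CCTb}, where the other is left open. We prove the remaining direction.

\begin{summarytheorem}[Theorem~\ref{thm:classification}]
The following are equivalent:
\begin{enumerate}
\item $W$ acts properly and cocompactly on a CAT(0) cube complex.
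\item $W$ is an HHG.
\item $W$ admits a coarsely equivariant coarse median.
\item Every flat of $W$ has type $\widetilde A_3$, $\widetilde B_n$, $\widetilde C_n$, or $\widetilde D_n$.
\end{enumerate}
\end{summarytheorem}

The new implication is (4)$\implies$(1). It is a case of Theorem~\ref{thm:framed}, which says that a finite index subgroup of $W$ is cocompactly cubulated as soon as it preserves a choice of rational coordinate directions in the flats. Some finite index subgroup always does, and in that setting we get more.

\begin{summarytheorem}[Theorem~\ref{thm:special}]
Every finitely generated Coxeter group has a finite index subgroup that is the fundamental group of a compact special cube complex.
\end{summarytheorem}

Haglund and Wise \cite{HW10} proved that $W$ is virtually special, but their quotient complex is compact only when there are no flats.

\subsection{A consequence for stable subgroups}
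By \cite{CCTa}, a finitely generated subgroup of $W$ is stable if and only if it is undistorted and \emph{purely loxodromic}, meaning that its infinite order elements act loxodromically on $\widehat\Sigma$. Compact specialness turns the metric condition into an algebraic one. A \emph{virtual retract} of $W$ is a retract of a finite index subgroup.

\begin{summarytheorem}[Corollary~\ref{cor:stable}]
Every Morse subgroup of $W$ has a finite index subgroup that is a virtual retract of $W$. A finitely generated subgroup is stable if and only if it is purely loxodromic and has such a finite index subgroup.
\end{summarytheorem}

\subsection{How can the walls be repaired?}
Cocompactness fails because the walls meet a flat in too many directions. Three lines in a plane can cross pairwise and bound an arbitrarily large triangle. We need two operations:
\begin{itemize}
\item \emph{Removing a direction.} If a wall meets a flat in an unwanted direction, we add to it, modulo $2$, a sparse periodic family of its translates. The result fills the flat coarsely and no longer has a direction there.
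\item \emph{Creating a direction.} In types $\widetilde A_3$ and $\widetilde D_n$ no reflection wall is parallel to a coordinate hyperplane. We produce new walls as pieces of level sets of an integer combination of wall counting functions.
\end{itemize}
The danger in the second operation is that a level set may run diagonally through some other product region. Reducing the roots modulo a prime confines this problem to certain parabolic subcomplexes. A further finite refinement then makes the counting functions bounded on all of those subcomplexes except the ones that come from flats.

\subsection{Related work}
The control of walls that we rely on is due to Caprace \cite{Cap06}. Projections to flats are the gate projections of \cite{CCTa,CCTb}, and Lemma~\ref{lem:kappa} is an elementary case of the hierarchical structure found there, including a version of Behrstock's inequality \cite{Beh06}. Congruence subgroups are also used in \cite{CCTb}. For crystallographic groups, cocompact cubulation was characterized by Hagen \cite{Hag14}.

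Deducing cocompactness from a Helly property goes back to Sageev \cite{Sag97}; see also \cite{HrW14}. Our first operation is modelled on the walls of cubical small cancellation theory \cite{Wis21}, and its analysis is ping-pong in the style of \cite{CLM12}. The second is an analogue of the cusped surfaces of prescribed slope of Cooper and Futer \cite{CF19}. The finite refinement adapts Shepherd's imitators \cite{She23}, which reinterpret the canonical completion of \cite{HW08}. Those require a compact cube complex, and Proposition~\ref{prop:model} supplies a substitute.

\subsection{Outline}
Section~\ref{sec:prelim} collects facts about walls and flats. Section~\ref{sec:criterion} gives a criterion for a system of generalized walls to yield a cocompact cubulation. Section~\ref{sec:grating} removes directions and Section~\ref{sec:splitting} creates them. Section~\ref{sec:theorems} proves the theorems above.

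\section{Preliminaries}\label{sec:prelim}

The Coxeter system $(W,S)$ is fixed throughout. The standard facts recalled here can be found in \cite{Dav08,Hum90} and \cite[Section~2]{CCTa}.

\subsection{Walls and roots}
We identify $W$ with the vertex set of $\Sigma$. Paths and connectivity in $W$ refer to $\Sigma^{(1)}$. Let $X\supset W$ be the vertex set of the Niblo--Reeves complex. This complex is locally finite and has finite dimension $N$. Its hyperplanes are the walls of $\Sigma$, with the same crossing and nesting relations. The distance $d$ between two vertices is the number of walls separating them.

A wall \emph{cuts} a set if both of its halfspaces meet the set. For $Y\subset X$, let $\hull Y$ be the intersection of the halfspaces containing $Y$. Then $d(\xi,\hull Y)$ is the number of walls separating $\xi$ from $Y$. Disjoint hulls are separated by a wall, and finitely many pairwise intersecting hulls share a vertex.

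A \emph{chain} is a sequence of walls with nested halfspaces. By Dilworth's Theorem, if no chain longer than $m$ separates a vertex from a set, then at most $Nm$ walls do. Distinct walls are \emph{neighbors} if no third wall separates them. For a wall $K$, let $Y_K\subset W$ be the set of endpoints of the edges of $\Sigma$ dual to $K$. Any other wall that cuts $Y_K$ crosses $K$.

A \emph{residue} is a coset $R=xW_J$ with $J\subset S$. It is convex, and a wall cuts it if and only if the corresponding reflection stabilizes it. Each $z\in W$ has a \emph{gate} $z'\in R$, such that every wall separating $z$ from $z'$ separates $z$ from $R$.

Let $\R^S$ have basis $(\alpha_s)$ and the symmetric form with $\form{\alpha_s}{\alpha_t}=-2\cos(\pi/m_{st})$ if $m_{st}<\infty$, and $\form{\alpha_s}{\alpha_t}=-3$ if $m_{st}=\infty$. Up to scale, this is a root basis in the sense of \cite[Section~2]{Cap06}. The generator $s$ acts by $v\mapsto v-\form{v}{\alpha_s}\alpha_s$. Walls correspond to pairs $\pm\gamma$ of roots, and the edge from $x$ to $xs$ is dual to the wall of $x\alpha_s$. The nonzero coordinates of a root all have the same sign. Two walls cross if and only if $|\form{\gamma}{\gamma'}|<2$.

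\begin{theorem}[{Caprace \cite[Theorem~C, Lemma~11, Proposition~24]{Cap06}}]\label{thm:caprace}\leavevmode
\begin{enumerate}
\item Neighbors are at uniformly bounded distance, so there are finitely many $W$--orbits of pairs of neighbors.
\item If the reflections in a set of walls generate an infinite dihedral group, then a wall crossing $8$ of them crosses all of them.
\item There is a constant $m_0$ with the following property. Let $v\in W$ and $\xi\in X$, and suppose that no wall dual to an edge of $\Sigma$ at $v$ separates $v$ from $\xi$. Then the reflections in any chain of more than $m_0$ walls separating $v$ from $\xi$ lie in a flat.
\end{enumerate}
\end{theorem}

\subsection{Flats}
The normalizer of a flat $P$ is $P\times P^\perp$, where $P^\perp$ is its centralizer. It is the stabilizer of a unique residue $R_P$. If $P=W_T$ then $R_P=W_{T\cup T^\perp}$, where $T^\perp$ consists of the generators outside $T$ that commute with $T$. The walls cutting $R_P$ are the \emph{$P$--walls} and the \emph{$P^\perp$--walls}, according to the factor containing the reflection. Elements of $P$ preserve both halfspaces of each $P^\perp$--wall.

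The group $P$ acts as a reflection group on a Euclidean space $E_P$ of dimension at least $2$. A subspace of $E_P$ is \emph{rational} if its direction is spanned by translations in $P$. The $P$--walls fall into finitely many parallel classes, which we call \emph{lines}. Each line is a biinfinite chain, and its walls cross all the other walls that cut $R_P$. Consecutive walls of a line are therefore neighbors. Any two walls of a line have parabolic closure $P$.

When $P=W_T$, the roots of a line are $\pm(\alpha+k\delta)$ for $k\in\Z$, where $\delta$ spans the radical of the form on $\R^T$. The coordinates of $\delta$ on $T$ are nonzero and of one sign. Hence a root is orthogonal to $\delta$ if and only if its wall cuts $R_P$.

Number the gaps of each line $\ell$ by consecutive integers, and let $\xi_\ell$ be the gap containing $\xi\in X$. Define $\pi_P(\xi):=(\xi_\ell)_\ell$, a point of a real coordinate space with the $\ell^1$ metric. The induced pseudometric $d_P$ on $X$ counts separating $P$--walls. For sets, $d_P$ means the minimal distance. We embed $E_P$ in the same coordinate space, using the affine functions that equal $k+\frac12$ on the wall between gaps $k$ and $k+1$.

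The set $\hull R_P$ is a product with one factor $\Z$ for each line, so the coordinates $\xi_\ell$ of its vertices can be changed freely without crossing other walls. Each $x\in W$ determines an \emph{alcove} of $E_P$. The residue $R_P$ contains a vertex with any prescribed alcove that agrees with a given $x\in W$ on all $P^\perp$--walls.

The vertices with a given alcove form a convex set, and adjacent alcoves are realized by adjacent vertices. Thus:
\begin{equation}\label{eq:connected}
\text{if $U\subset E_P$ is open and connected, the vertices whose alcoves meet $U$ form a connected set.}
\end{equation}

Distinct flats are \emph{orthogonal}, $P\perp Q$, if they commute, and \emph{transverse}, $P\trans Q$, otherwise. At most $N$ flats are pairwise orthogonal. Fix a vertex $o_P\in R_P$ for each flat. Let $\kappa\geq1$ be at least the number of lines in any flat, and large enough for the next lemma. Then $\pi_P(x)$ is within $\kappa$ of every point of the alcove of $x$. Also, for given $x,z\in W$, only finitely many flats have $d_P(x,z)>\kappa$, since each is determined by two walls separating $x$ from $z$.

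\begin{lemma}\label{lem:kappa}
For $\kappa$ large enough, the following hold for all flats $P\trans Q$.
\begin{enumerate}
\item A halfspace that misses $R_P$ has $d_P$--diameter at most $\kappa$. (This item does not involve $Q$.)
\item $d_P(\xi,o_Q)\leq\kappa$ for all $\xi\in\hull R_Q$.
\item $\min\{d_P(\xi,o_Q),d_Q(\xi,o_P)\}\leq\kappa$ for all $\xi\in X$. In particular, if $Y$ has $d_P$--diameter greater than $2\kappa$ then $d_Q(o_P,Y)\leq\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\gamma$ be the root of the halfspace. A $P$--wall that cuts the halfspace also cuts its complement, so it crosses the wall of $\gamma$. If $8$ walls of one line did so then all would, by Theorem~\ref{thm:caprace}(2). Then $|\form{\gamma}{\alpha+k\delta}|<2$ for all $k$, so $\form{\gamma}{\delta}=0$ and the wall of $\gamma$ cuts $R_P$, a contradiction.

(2) If two walls of a line of $P$ cut $R_Q$ then $P\leq Q\times Q^\perp$. By irreducibility $P=Q$ or $P\perp Q$. So at most one wall of each line cuts $R_Q$.

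(3) If $d_P(\xi,o_Q)$ exceeds the number of lines of $P$, then some $P$--wall separates $\xi$ from $R_Q$. Its halfspace containing $\xi$ misses $R_Q$ and meets $R_P$. Now (1) and (2) bound $d_Q(\xi,o_P)$.
\end{proof}

The next lemma says that flats account for the whole difference between $X$ and $W$.

\begin{lemma}\label{lem:nearW}
For every $r$ there is $r'$ such that if $\xi\in X$ has $d_P(\xi,W)\leq r$ for all flats $P$, then $d(\xi,W)\leq r'$.
\end{lemma}
\begin{proof}
Let $v\in W$ be closest to $\xi$. Suppose that $d_P(v,\xi)>\max\{r,\kappa\}$ for some $P$. Choose $v'\in R_P$ with $d_P(v',\xi)\leq r$ that agrees with $v$ on all $P^\perp$--walls. If a wall not cutting $R_P$ separates $\xi$ from $v'$, then it separates $\xi$ from $v$, by Lemma~\ref{lem:kappa}(1). So $d(v',\xi)<d(v,\xi)$, a contradiction.

By the choice of $v$, Theorem~\ref{thm:caprace}(3) applies. It bounds chains separating $v$ from $\xi$ by $\max\{m_0,r,\kappa\}$, and Dilworth's Theorem bounds $d(v,\xi)$.
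\end{proof}

\section{A criterion for cocompactness}\label{sec:criterion}

Section~\ref{sec:tame} introduces the generalized walls that we use and shows that they meet flats in subspaces. Section~\ref{sec:helly} proves that the dual cube complex is cocompact when these subspaces are parallel to coordinate directions.

\subsection{Tame systems of tracks}\label{sec:tame}
A \emph{track} is a set of edges of $\Sigma$ containing an even number of the edges of each $2$--cell. Since $\Sigma$ is simply connected, a track is the set of edges joining the two \emph{sides} of a partition of $W$. We allow one side to be empty. Two tracks \emph{cross} if each side of one meets each side of the other. For $x\in W$ and $\emptyset\ne Y\subset W$, set:
\[
\Delta(x,Y):=\max\bigl\{d(x,\hull Y),\ \sup\nolimits_P d_P(x,Y)\bigr\}\leq d(x,Y).
\]

\begin{definition}
A \emph{system} for a finite index subgroup $G\leq W$ is a $G$--set $\cY$ with an equivariant assignment, to each member $y$, of a track and a \emph{carrier} $Y$. The carrier is a nonempty subset of $W$ containing the endpoints of the edges of the track. The system is \emph{tame} if for all $x$ and $r$ only finitely many members have $\Delta(x,Y)\leq r$.
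\end{definition}

Carriers are always denoted by the corresponding capital letter. In a tame system the pairs $(x,y)$ with $\Delta(x,Y)\leq r$ form finitely many $G$--orbits. Therefore $d(x,Y)$ is bounded in terms of $\Delta(x,Y)$, each vertex lies in boundedly many carriers, and the stabilizer of $y$ has finitely many orbits in $Y$.

\begin{lemma}\label{lem:linear}
In a tame system, each $\pi_P(Y)$ is at uniformly bounded Hausdorff distance from a rational affine subspace of $E_P$. Write $A_P(y)$ for its direction. The pairs $(y,P)$ with $A_P(y)\neq0$ form finitely many $G$--orbits.
\end{lemma}
\begin{proof}
If $Y$ has $d_P$--diameter at most $2\kappa$ then a point will do, so suppose not. Let $z'$ be the gate on $R_P$ of some $z\in Y$. A wall separating $z'$ from $Y$ would put $Y$ in a halfspace missing $R_P$, contrary to Lemma~\ref{lem:kappa}(1). If $Q=P$ or $Q\perp P$, then $Q$--walls cut $R_P$, so $d_Q(z,z')=0$. If $Q\trans P$, then $d_Q(z',Y)\leq2\kappa$, by Lemma~\ref{lem:kappa}(2),(3). Thus $\Delta(z',Y)\leq2\kappa$, so $d(z',Y)\leq r$ for a constant $r$ of the system.

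It follows that $\pi_P(Y)$ is within Hausdorff distance $r$ of $\pi_P(Y_P)$, where $Y_P:=\{u\in R_P\mid d(u,Y)\leq r\}$. A vertex lies in $R_P$ for only finitely many $P$, so the triples $(y,P,u)$ with $u\in Y_P$ form finitely many orbits. Hence so do the pairs $(y,P)$ under consideration, and the stabilizer of such a pair has finitely many orbits in $Y_P$. This stabilizer acts on $E_P$ through a subgroup of $P$, and an orbit of such a subgroup is at finite Hausdorff distance from a rational subspace.
\end{proof}

\begin{definition}
A \emph{framing} for $G$ is a $G$--equivariant choice, for each flat $P$, of $\dim E_P$ rational hyperplane directions with linearly independent normals. A member $y$ is \emph{straight at $P$} if $A_P(y)$ is zero, a frame direction, or the full space. A system is \emph{straight} if every member is straight at every flat.
\end{definition}

\begin{definition}
A member $y$ \emph{splits} $P$ along a hyperplane $H\subset E_P$ if there is an $r$ such that $\pi_P(Y)$ lies within $r$ of $H$, and the track separates any two vertices whose alcoves are farther than $r$ from $H$ on opposite sides.
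\end{definition}

In this case $Y$ meets every path in $R_P$ that follows a long enough segment across $H$. So $A_P(y)$ is the direction of $H$. If $Q\perp P$, such a path can be chosen with any prescribed alcove in $E_Q$. Thus:
\begin{equation}\label{eq:splitperp}
\text{if $y$ splits $P$ and $Q\perp P$, then $A_Q(y)$ is the full space.}
\end{equation}

\subsection{The Helly property}\label{sec:helly}
The nonempty tracks of a tame system make $W$ a wallspace, so they have a dual CAT(0) cube complex; see \cite{HrW14}.

\begin{proposition}\label{prop:criterion}
If $\cY$ is a tame straight system for $G$, then $G$ acts cocompactly on the dual cube complex. The action is proper if the number of members separating $1$ from $x$ tends to infinity with $d(1,x)$.
\end{proposition}
\begin{proof}
Suppose $y$ and $y'$ cross. Then $W$ is not the union of a connected set missing $Y$ and a connected set missing $Y'$. Otherwise each set would lie on one side of the corresponding track, and the two remaining sides would be disjoint. Applied to the halfspaces of a wall, this shows that $\hull Y$ meets $\hull Y'$. It also gives a uniform bound $d_P(Y,Y')\leq C_1$. Indeed, if the subspaces of Lemma~\ref{lem:linear} were far apart, some hyperplane of $E_P$ would separate them and be far from both, and \eqref{eq:connected} would give a forbidden decomposition.

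Now let $y_1,\dots,y_k$ cross pairwise. All constants below are independent of $k$. For each flat $P$ the associated subspaces are pairwise close. If one is a point, take that point. Otherwise choose one hyperplane from each direction that occurs, and take a point in their intersection. In either case we obtain $v_P\in W$ with $d_P(v_P,Y_i)\leq C_2$ for all $i$.

Choose $\xi\in\bigcap_i\hull Y_i$. Call $P$ \emph{bad} if $d_P(\xi,Y_i)>2\kappa+C_1$ for some $i$. If $P$ is bad then $\xi\in\hull R_P$. Otherwise $\xi$ lies in a halfspace missing $R_P$, this halfspace meets every $Y_i$, and Lemma~\ref{lem:kappa}(1) gives a contradiction.

Bad flats are pairwise orthogonal. Suppose instead that $P\trans Q$ are bad, with $d_P(\xi,Y_i)>2\kappa$. We have $d_P(\xi,o_Q)\leq\kappa$ and $d_Q(\xi,o_P)\leq\kappa$. So each $z\in Y_i$ has $d_P(z,o_Q)>\kappa$, hence $d_Q(z,\xi)\leq2\kappa$. Then $d_Q(\xi,Y_j)\leq2\kappa+C_1$ for all $j$, and $Q$ is not bad.

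Define $\xi'\in X$ by changing $\pi_P(\xi)$ to $\pi_P(v_P)$ for each of the at most $N$ bad flats, crossing no other walls. A wall separating $\xi'$ from $Y_i$ is a $P$--wall separating $v_P$ from $Y_i$, for some bad $P$. So $d(\xi',\hull Y_i)\leq NC_2$. If $Q$ is not bad then $d_Q(\xi,\xi')\leq2N\kappa$, by Lemma~\ref{lem:kappa}(2). Thus $d_Q(\xi',Y_i)$ is uniformly bounded for all $Q$ and $i$. By Lemma~\ref{lem:nearW}, $\xi'$ is uniformly close to some $x\in W$, and so all the $\Delta(x,Y_i)$ are uniformly bounded.

By tameness, $k$ is bounded and there are finitely many orbits of pairwise crossing families. Maximal cubes correspond to maximal such families, so the action is cocompact. Finally, the distance in the dual complex between two points of $W$ is the number of tracks separating them, and each nonempty track comes from boundedly many members. This gives the statement about properness.
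\end{proof}

\section{Removing directions}\label{sec:grating}

Let $\cY$ be a tame system for $G$. A $G$--invariant equivalence relation on $\cY$ defines a new system $\widehat\cY$, whose members are the classes $\hat y$. The carrier $\widehat Y$ is the union of the carriers in the class, and the track is the sum of their tracks modulo $2$. The sum makes sense because each edge lies in finitely many tracks.

\begin{theorem}\label{thm:grating}
Let $\cB$ be a $G$--invariant set of pairs $(y,P)$ with $A_P(y)\neq0$, such that distinct flats paired with the same member are transverse. For every $D\geq0$ there is a $G$--invariant equivalence relation with the following properties.
\begin{enumerate}
\item $\widehat\cY$ is tame.
\item If some member of $\hat y$ is paired with $Q$, then $A_Q(\hat y)$ is the full space. Otherwise $A_Q(\hat y)=A_Q(y')$ for some $y'\in\hat y$.
\item If $y$ splits $Q$ along $H$ and is not paired with $Q$, then $\hat y$ splits $Q$ along $H$.
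\item If $y\neq y'$ are equivalent, then $d_P(Y,Y')\geq D$ for some $P$ paired with $y$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:trails} defines the relation and sets up the ping-pong. Section~\ref{sec:nearest} compares a class with its member nearest to a given vertex, and proves the theorem.

\subsection{Trails}\label{sec:trails}
Set $\lambda:=D+20\kappa$. For $(y,P)\in\cB$, let $L(y,P)$ be the group of $n$th powers of those translations in $P\cap G$ that are orthogonal to $A_P(y)$. By rationality, this is a lattice in the orthogonal complement of $A_P(y)$. By Lemma~\ref{lem:linear} we can choose $n$, and then $\mu\geq2\kappa$, so that for all $(y,P)\in\cB$:
\begin{itemize}
\item $d_P(Y,tY)\geq\lambda$ for all $1\neq t\in L(y,P)$;
\item each $x\in W$ has $d_P(x,tY)\leq\mu$ for some $t\in L(y,P)$.
\end{itemize}
Our equivalence relation is generated by $y\sim ty$ for $t\in L(y,P)$. Note that $(ty,P)\in\cB$ and $L(ty,P)=L(y,P)$.

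A \emph{trail} is a sequence $y_0,P_1,y_1,\dots,P_k,y_k$ with $y_i=t_iy_{i-1}$ for some $1\neq t_i\in L(y_{i-1},P_i)$, and with $P_i\neq P_{i+1}$. Equivalent members are joined by a trail, and the reverse of a trail is a trail. Since $P_i$ and $P_{i+1}$ are both paired with $y_i$, they are transverse.

If $(y,P)\in\cB$ and $Q\trans P$, then $\pi_P(Y)$ is unbounded, so Lemma~\ref{lem:kappa}(3) gives:
\begin{equation}\label{eq:shield}
d_Q(o_P,Y)\leq\kappa,\qquad\text{and}\qquad d_P(z,o_Q)>\kappa\implies d_Q(z,Y)\leq2\kappa.
\end{equation}

\begin{lemma}\label{lem:trail}
Consider a trail and a vertex $z\in W$.
\begin{enumerate}
\item If $d_{P_j}(z,Y_j)>2\kappa$, then for all $i>j$ we have $d_{P_i}(z,Y_{i-1})\leq2\kappa$ and $d_{P_i}(z,Y_i)\geq\lambda-2\kappa$.
\item If $z\in Y_j$, then $d_{P_i}(z,Y_{i-1})\leq2\kappa$ for $i>j$, and $d_{P_i}(z,Y_i)\leq2\kappa$ for $i\leq j$.
\item The flats $P_i$ are distinct.
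\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:shield} for $(y_j,P_{j+1})$, we have $d_{P_j}(z,o_{P_{j+1}})>\kappa$. By \eqref{eq:shield} for $(y_j,P_j)$, we get $d_{P_{j+1}}(z,Y_j)\leq2\kappa$. So $d_{P_{j+1}}(z,Y_{j+1})\geq\lambda-2\kappa$, and we continue by induction.

(2) Apply (1) to the trail and to its reverse.

(3) Suppose $P_i=P_j=P$ with $i<j$. By (2), a point of $Y_j$ is within $d_P$--distance $2\kappa$ of a point of $Y_i$, which is within $2\kappa$ of $Y_{j-1}$. This contradicts $d_P(Y_{j-1},Y_j)\geq\lambda$.
\end{proof}

\subsection{Nearest members}\label{sec:nearest}
Say that $y$ is \emph{nearest} to $x\in W$ if $d_P(x,Y)\leq d_P(x,tY)$ whenever $(y,P)\in\cB$ and $t\in L(y,P)$. In that case $d_P(x,Y)\leq\mu$, and $d_P(x,tY)\geq\lambda/2$ for $t\neq1$.

\begin{lemma}\label{lem:nearest}
Every class has a member nearest to $x$.
\end{lemma}
\begin{proof}
Start at any member $y_0$. Whenever the condition fails for some $P$, pass to the translate minimizing $d_P(x,\cdot)$. This produces a trail with $d_{P_i}(x,Y_{i-1})>\lambda/2$. Fix $z\in Y_0$. By Lemma~\ref{lem:trail}, the $P_i$ are distinct and $d_{P_i}(x,z)>\lambda/2-2\kappa>\kappa$. Only finitely many flats satisfy this inequality, so the process stops.
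\end{proof}

Say that $y_0$ \emph{faces} $x$ if $d_P(x,tY_0)>4\kappa$ whenever $(y_0,P)\in\cB$ and $1\neq t\in L(y_0,P)$. A nearest member faces $x$. If $y_0$ faces $x$, then Lemma~\ref{lem:trail} gives, for any trail from $y_0$ to $y_k$:
\begin{equation}\label{eq:faces}
d_{P_i}(x,z)>2\kappa\quad\text{for all $i$ and all $z\in Y_k$.}
\end{equation}

\begin{lemma}\label{lem:faces}
If $y_0$ faces $x$ and is not paired with $Q$, then $d_Q(x,Y_0)\leq d_Q(x,\widehat Y_0)+2\kappa$.
\end{lemma}
\begin{proof}
Take a trail from $y_0$ and a vertex $z\in Y_k$. Translations in flats orthogonal to $Q$ do not change $\pi_Q$. So if every $P_i\perp Q$, then $d_Q(x,Y_0)\leq d_Q(x,z)$.

Otherwise let $P_i$ be the first flat that is not orthogonal to $Q$, so that $\pi_Q(Y_{i-1})=\pi_Q(Y_0)$. We have $P_i\neq Q$, by hypothesis if $i=1$, and because $P_{i-1}\trans P_i$ if $i>1$. By \eqref{eq:faces}, one of $x$ and $z$ has $d_{P_i}$--distance more than $\kappa$ from $o_Q$. By \eqref{eq:shield}, that vertex has $d_Q$--distance at most $2\kappa$ from $Y_{i-1}$. So $d_Q(x,Y_0)\leq d_Q(x,z)+2\kappa$.
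\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grating}]
(1) Suppose $\Delta(x,\widehat Y)\leq r$ with $r$ an integer, and let $y_0\in\hat y$ be nearest to $x$. It suffices to bound $\Delta(x,Y_0)$ in terms of $r$. Lemma~\ref{lem:faces} gives $d_Q(x,Y_0)\leq\max\{\mu,r+2\kappa\}$ for all $Q$.

Let $K_1,\dots,K_m$ be a chain separating $x$ from $Y_0$, ordered from $x$, with $m>r$. Then $K_{r+1}$ does not separate $x$ from $\widehat Y$. So there are a trail from $y_0$ and a vertex $z\in Y_k$ on the same side as $x$ of each of $K_{r+1},\dots,K_m$. Let $K$ be one of these walls.

Since $K$ separates $Y_0$ from $z$, it cannot be a $P_i^\perp$--wall for every $i$. Take the first $i$ for which it is not. The earlier translations preserve the halfspaces of $K$, so $K$ separates $Y_{i-1}$ from $\{x,z\}$. By \eqref{eq:faces}, both halfspaces have $d_{P_i}$--diameter greater than $\kappa$. Thus $K$ cuts $R_{P_i}$, and it is a $P_i$--wall. Since $P_i$--walls cross $P_i^\perp$--walls, the index $i$ is the same for all of $K_{r+1},\dots,K_m$. Therefore $m-r\leq d_{P_i}(x,Y_{i-1})\leq\mu$, using Lemma~\ref{lem:trail}(1) when $i>1$. Dilworth's Theorem gives $d(x,\hull Y_0)\leq N(r+\mu)$.

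(2) The first assertion follows from the choice of $\mu$. For the second, let $y_0\in\hat y$ be nearest to $o_Q$, and let $z\in\widehat Y$. Choose $x\in R_Q$ with $d_Q(x,z)=0$ that differs from $o_Q$ only across $Q$--walls. Then $d_P(x,o_Q)\leq\kappa$ for all $P\neq Q$, so $y_0$ faces $x$. Lemma~\ref{lem:faces} gives $d_Q(z,Y_0)\leq2\kappa$. Hence $A_Q(\hat y)=A_Q(y_0)$.

(4) Join $y_0=y$ to $y_k=y'$ by a trail. By Lemma~\ref{lem:trail}(2), every $z\in Y_k$ has $d_{P_1}(z,Y_0)\geq\lambda-2\kappa\geq D$.

(3) Consider a trail from $y_0=y$ with $k\geq1$. By \eqref{eq:splitperp}, $L(y,P)$ is trivial when $P\perp Q$, so $P_1\trans Q$. Since $\pi_Q(Y)$ is unbounded, $d_{P_1}(o_Q,Y)\leq\kappa$. The estimate in (4) now gives $d_{P_1}(z,o_Q)>\kappa$, hence $d_Q(z,o_{P_1})\leq\kappa$, for all $z\in Y_k$. By \eqref{eq:shield}, $\pi_Q(Y_k)$ lies in a ball of radius $\kappa$ centered within $\kappa$ of $\pi_Q(Y)$.

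So $\pi_Q(\widehat Y)$ stays near $H$. The complement of a ball in $E_Q$ is connected, so by \eqref{eq:connected} any two vertices whose alcoves are far from $H$ are joined by a path missing $Y_k$. Thus no member of $\hat y$ other than $y$ separates them, and $\hat y$ separates them exactly when $y$ does.
\end{proof}

\section{Creating directions}\label{sec:splitting}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:splitting}
For every flat $P$ and rational hyperplane direction $A$ in $E_P$, some finite index subgroup of $W$ has a tame system with a member that splits $P$ along a hyperplane of direction $A$.
\end{theorem}

Sections~\ref{sec:colors} and~\ref{sec:models} do not depend on $P$, and are used again for specialness. Section~\ref{sec:height} constructs a height function, and Section~\ref{sec:levels} takes pieces of its level sets.

\subsection{Colors}\label{sec:colors}
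Let $\cO$ be the ring generated by the numbers $\form{\alpha_s}{\alpha_t}$. It is a free abelian group of finite rank, and the roots lie in $\cO^S$. For a prime $p$, write $\equiv$ for congruence modulo $p\cO$. The \emph{color} of a wall, or of an edge dual to it, is its pair of roots modulo $p$.

Let $\mathcal C$ be the set of values $\form{\gamma}{\gamma'}$ for crossing walls. It is finite by Theorem~\ref{thm:caprace}(1). Applying the same result to each $W_J$, we can fix an odd prime $p>|\mathcal C|$ such that:
\begin{itemize}
\item[(C1)] No element of $\mathcal C$ is congruent to $\pm2$, or to a value $\form{\gamma}{\gamma'}$ for disjoint neighbors.
\item[(C2)] Neighbors have different colors.
\item[(C3)] If $J\subset S$ and $\gamma,\gamma'$ are roots of $W_J$ whose walls are neighbors, then there is $w\in W_J$ such that, for all $s\in S$, $\form{\alpha_s}{w(\gamma'-\gamma)}\equiv0$ only if $\form{\alpha_s}{w(\gamma'-\gamma)}=0$.
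\end{itemize}
Indeed, these conditions ask that finitely many nonzero elements remain nonzero modulo $p$.

Fix a torsion-free normal subgroup $G_0\leq W$ of finite index that acts trivially on $(\cO/p\cO)^S$. It preserves colors. If $g\in G_0$ normalizes a flat $Q$ and $\gamma$ is a root of $Q$, then $\form{\gamma}{g\gamma}\equiv2$. By (C1), $g$ preserves each line of $Q$, and since $2\not\equiv-2$ it preserves the orientation of the line.

We can therefore choose, $G_0$--equivariantly, an orientation of every line and a set of $\dim E_Q$ \emph{basic} lines in each flat $Q$ whose normals are linearly independent. The other lines are \emph{extra}. The directions of the basic lines form a framing for $G_0$.

Two colors \emph{commute} if some two walls with these colors cross. Let $\cR$ be the right-angled Coxeter group generated by the colors, with these commutation relations. The boundary of a $2$--cell of $\Sigma$ crosses each of a set of pairwise crossing walls twice. So reading the colors along a path from $1$ to $x$ gives a well-defined map $\sigma\colon W\to\cR$, and $\sigma(gx)=\sigma(g)\sigma(x)$ for $g\in G_0$.

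Let $Y\subset W$. A color $c$ is \emph{available} at $\xi\in\hull Y$ if an edge of $\hull Y$ at $\xi$ has color $c$. By (C2) that edge is unique. Let $\xi*c$ be its other endpoint, and set $\xi*c:=\xi$ if $c$ is not available. By (C1), two edges at a vertex with commuting colors span a square. Hence $*$ is a right action of $\cR$ on $\hull Y$, and:
\begin{equation}\label{eq:available}
\text{if $c'$ equals or commutes with $c$, then $c'$ is available at $\xi$ if and only if it is available at $\xi*c$.}
\end{equation}

\subsection{Finite models}\label{sec:models}
We need a version of this action with finitely many $G_0$--orbits of vertices. We obtain it by wrapping around in the extra lines, far from $W$. Call $Y\subset W$ \emph{$C$--admissible} if, for every flat $Q$, either $Y$ has $d_Q$--diameter at most $C$, or every wall of every extra line of $Q$ cuts $Y$.

Residues, including $W$, are $\kappa$--admissible. Indeed, if two walls of a line of $Q$ cut a residue, then $Q$ stabilizes it and all $Q$--walls cut it.

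\begin{proposition}\label{prop:model}
For every $C$ there are a $G_0$--invariant set $W\subset X^\circ\subset X$ with finitely many orbits, and a $G_0$--equivariant retraction $\nu$ of its $1$--neighborhood onto it, with the following property. For every $C$--admissible $Y$, the rule $\xi\cdot c:=\nu(\xi*c)$ defines a right action of $\cR$ on $Y^\circ:=X^\circ\cap\hull Y$, and \eqref{eq:available} holds with $\xi\cdot c$ in place of $\xi*c$.
\end{proposition}
\begin{proof}
For an extra line $\ell$ of $Q$, let $e_\ell(\xi)$ be $\xi_\ell$ minus the $\ell$--coordinate of the point of $E_Q$ with the same basic coordinates as $\xi$. Then $e_{g\ell}(g\xi)=e_\ell(\xi)$ for $g\in G_0$. Choose $\beta\geq1$ so that every $e_\ell$ is $\beta$--Lipschitz, and so that $|e_\ell|\leq\beta$ on each of the following sets:
\begin{itemize}
\item $W$, and the complement of $\hull R_Q$;
\item $\hull R_P$, for $P\trans Q$;
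\item $\hull Y$, when $Y\subset W$ has $d_Q$--diameter at most $C$.
\end{itemize}
This is possible because all these vertices are at bounded $d_Q$--distance from $W$, by Lemma~\ref{lem:kappa}. Fix a multiple $M>10\beta$ of $p$, and set:
\[
X^\circ:=\{\xi\in X\mid -M\leq e_\ell(\xi)<M\text{ for every extra line }\ell\}.
\]
By Lemma~\ref{lem:nearW}, $X^\circ$ lies in a bounded neighborhood of $W$, so it has finitely many $G_0$--orbits.

Say that $\xi$ is \emph{deep} in an extra line $\ell$ of $Q$ if $|e_\ell(\xi)|>2\beta$. Then $\xi$ and all adjacent vertices lie in $\hull R_Q$. The flats having a line in which $\xi$ is deep are pairwise orthogonal.

Let $\tau_\ell$ be the automorphism of $\hull R_Q$ that adds $2M$ to the $\ell$--coordinate. It preserves colors, since these are $p$--periodic along $\ell$. It adds $2M$ to $e_\ell$, and does not change $e_{\ell'}$ for any other extra line $\ell'$ of $Q$ or of a flat orthogonal to $Q$. For $\ell'$ in a transverse flat, $|e_{\ell'}|\leq\beta$ both before and after applying $\tau_\ell$. If some vertex of $\hull Y$ is deep in $\ell$, then all walls of $\ell$ cut $Y$, so $\tau_\ell$ preserves $\hull Y\cap\hull R_Q$.

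Suppose $|e_\ell(\xi)|\leq M+2\beta$ for all $\ell$. Define $\nu(\xi)\in X^\circ$ by applying $\tau_\ell^{\pm1}$, with the appropriate sign, for each $\ell$ with $e_\ell(\xi)\notin[-M,M)$. These finitely many shifts commute, and $\nu$ preserves $\hull Y$.

Now let $\xi\in\hull Y$ be within distance $1$ of $X^\circ$. Then $\nu(\xi)=\tau\xi$, where $\tau$ is a product of shifts in lines in which both $\xi$ and $\tau\xi$ are deep. So $\tau$ matches the edges of $\hull Y$ at $\xi$ with those at $\nu(\xi)$, preserving colors. In particular, the same colors are available at both vertices, and $\nu(\xi)*c=\tau(\xi*c)$. The vertices $\xi*c$ and $\tau(\xi*c)$ differ only by shifts in lines in which both are deep, so they have the same image under $\nu$.

It follows that $(\xi\cdot c)\cdot c'=\nu(\xi*c*c')$ for all $\xi\in Y^\circ$. Thus the relations of $\cR$ and property \eqref{eq:available} pass from $*$ to the new rule.
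\end{proof}

\subsection{A height function}\label{sec:height}
We now fix $P$ and $A$ as in Theorem~\ref{thm:splitting}. After conjugating, $P=W_T$. Let $\cL$ be the $P$--orbit of one line. Since $P$ fixes the radical of $\R^T$, there is a single vector $\delta$ such that each $\ell\in\cL$ consists of walls $K^\ell_k$ with roots $\alpha_\ell+k\delta$. Number things so that $K^\ell_k$ lies between gaps $k$ and $k+1$, and the vertex $1$ lies in gap $0$.

The point group of $P$ is irreducible, so the normals of the lines in $\cL$ span. Hence there are integers $a_\ell$ such that the level sets of $\sum_{\ell\in\cL}a_\ell\xi_\ell$ in $E_P$ have direction $A$.

Call a wall \emph{null} if its root satisfies $\form{\gamma}{\delta}\equiv0$. A \emph{block} is a component of the graph with vertex set $W$ whose edges are those dual to null walls. The edge from $x$ to $xs$ is null exactly when $\form{\alpha_s}{x^{-1}\delta}\equiv0$, and then $(xs)^{-1}\delta\equiv x^{-1}\delta$. So the block of $x$ is the residue
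\[
xW_J,\qquad J=\{s\in S\mid\form{\alpha_s}{x^{-1}\delta}\equiv0\}.
\]
The group $G_0$ permutes the blocks. Distinct blocks are separated by a wall that is not null, so their hulls are disjoint. By (C3) applied to consecutive walls of a line in $\cL$, the block of $1$ is $R_P$.

Call a block \emph{Euclidean} if it is cut by two neighbors with roots satisfying $\gamma'-\gamma\equiv\delta$.

\begin{lemma}\label{lem:block}
A Euclidean block equals $R_Q$ for some flat $Q$ such that no two roots of $Q^\perp$--walls have difference congruent to $\delta$.
\end{lemma}
\begin{proof}
By (C3), we can write the block as $xW_J$ with $x$ chosen so that $\rho:=x^{-1}(\gamma'-\gamma)$ satisfies $J=\{s\mid\form{\alpha_s}{\rho}=0\}$. The roots $x^{-1}\gamma$ and $x^{-1}\gamma'$ are supported in $J$, so they are orthogonal to $\rho$. Hence $\form{\gamma}{\gamma'}=2$. It follows that the vectors $x^{-1}\gamma+k\rho$ are all roots, supported in one irreducible component $I$ of $J$. The coordinates of each have one sign, so the same is true of $\rho\neq0$.

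Thus $\rho$ is a vector of one sign in the radical of $\R^I$. Since $I$ is connected and the off-diagonal entries of the form are nonpositive, $\rho$ has full support in $I$. For $v\in\R^I$ we have:
\[
\form vv=-\tfrac12\sum_{s,t\in I}\form{\alpha_s}{\alpha_t}\rho_s\rho_t\,(v_s/\rho_s-v_t/\rho_t)^2\geq0.
\]
So the form on $\R^I$ is positive semidefinite and degenerate. Our choice of the value $-3$ excludes infinite labels, so $I$ is affine of rank at least $3$. Moreover $J=I\cup I^\perp$, so the block is $R_Q$ for $Q=xW_Ix^{-1}$.

Finally, differences of roots of $Q^\perp$ lie in $x\cO^{I^\perp}$, whereas $\delta\equiv x\rho\in x\cO^I$ is nonzero modulo $p$, by (C2).
\end{proof}

Non-Euclidean blocks may still be cut by walls with all the colors of a line. The next lemma rules this out for a finer coloring. Its proof follows the idea of Shepherd's imitators \cite{She23}.

\begin{lemma}\label{lem:shades}
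The colors can be refined into finitely many \emph{shades}, invariant under a finite index subgroup $G_1\leq G_0$, so that no non-Euclidean block is cut by walls with the shades of both $K^\ell_k$ and $K^\ell_{k+1}$, for any $\ell\in\cL$ and $k\in\Z$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:model} with $C=\kappa$. Let $\Omega$ be the quotient by $G_0$ of the disjoint union of the sets $R^\circ$, over all non-Euclidean blocks $R$. It is a finite set with a right action of $\cR$. Two edges at a vertex are dual to neighbors, so no point of $\Omega$ is moved by the colors of both $K^\ell_k$ and $K^\ell_{k+1}$.

For a wall $K$ of color $c$, set $\theta(K):=\sigma(x)c\,\sigma(x)^{-1}$ for $x\in Y_K$. This does not depend on $x$, since the other walls cutting $Y_K$ cross $K$. The shade of $K$ consists of its color and the permutation of $\Omega$ induced by $\theta(K)$. Shades are preserved by the group $G_1$ of those $g\in G_0$ for which $\sigma(g)$ acts trivially on $\Omega$.

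Let $R$ be a non-Euclidean block, and write $[x]\in\Omega$ for the class of $x\in R$. If $xx'$ is an edge of $R$ of color $c$, then $[x]\cdot c=[x']$. Also $[x']\neq[x]$, since $G_0$ contains no reflection. Therefore $\omega:=[x]\cdot\sigma(x)^{-1}$ is independent of $x\in R$, and it is moved by $\theta(K)$ for every wall $K$ cutting $R$.

Let $c_0$ and $c_1$ be the colors of $K^\ell_k$ and $K^\ell_{k+1}$. Choose $x_0,x_1\in R_P$ between these two walls, adjacent to the first and the second, respectively. Every wall separating $x_0$ from $x_1$ crosses $K^\ell_{k+1}$. So $\theta(K^\ell_{k+i})=\sigma(x_0)c_i\sigma(x_0)^{-1}$ for $i=0,1$. If $R$ were cut by walls of both shades, then $\omega\cdot\sigma(x_0)$ would be moved by both $c_0$ and $c_1$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:height}
There are a function $h\colon W\to\Z$, a finite index subgroup $G_2\leq G_1$, and a constant $b$ such that:
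\begin{enumerate}
\item $h(gx)=h(g)+h(x)$ for $g\in G_2$ and $x\in W$.
\item $h(x)=\sum_\ell a_\ell x_\ell$ for $x\in R_P$.
\item $h$ varies by at most $b$ on each edge, each $2$--cell, each non-Euclidean block, and each $Y_K$ with $K$ not null.
\item $|h(u)-h(u')|\leq b\,d_Q(u,u')+b$ on each Euclidean block $R_Q$, with $Q$ as in Lemma~\ref{lem:block}.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\ell\in\cL$. For each shade $\chi$, let $j_\chi$ be the involution of $\Z$ that exchanges $k$ and $k+1$ whenever $K^\ell_k$ has shade $\chi$, and fixes all other integers. This is well defined by (C2). Set $f_\ell(1):=0$, and $f_\ell(x'):=j_\chi(f_\ell(x))$ when $xx'$ is an edge of shade $\chi$. By (C1), two walls whose colors both occur in $\ell$ never cross. So the rule is consistent around every $2$--cell and defines a function on $W$, which changes by at most $1$ along an edge. Set $h:=\sum_\ell a_\ell f_\ell$.

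(1) The shades along the lines of $\cL$ have a common period $m$, so the $j_\chi$ commute with translation by $m$. Let $G_2$ consist of the $g\in G_1$ such that, for each $\ell$, the product of the involutions along a path from $1$ to $g$ is trivial on $\Z/m\Z$. For such $g$ we have $f_\ell(g)\in m\Z$, and so $f_\ell(gx)=f_\ell(g)+f_\ell(x)$.

(2) A wall that cuts $R_P$ and is not in $\ell$ crosses the walls of $\ell$, so its color does not occur in $\ell$. Hence $f_\ell(x)=x_\ell$ on $R_P$.

(3) Edges and $2$--cells have bounded diameter. A path on which $f_\ell$ takes $i+1$ values crosses walls with the shades of $i$ consecutive walls of $\ell$. So $f_\ell$ takes at most two values on a non-Euclidean block, by Lemma~\ref{lem:shades}.

Let $K$ be a wall that is not null, with root $\gamma$. Its color does not occur in $\ell$. Suppose $f_\ell$ differs by at least $p$ at two points of $Y_K$. Following a geodesic between them, we see that $K$ crosses walls with all the colors of $\ell$. Then the $p$ distinct residues $\form{\gamma}{\alpha_\ell}+k\form{\gamma}{\delta}$ are all represented in $\mathcal C$. This contradicts $p>|\mathcal C|$.

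(4) Join $u$ to $u'$ in $R_Q$ by crossing first $d_Q(u,u')$ $Q$--walls and then only $Q^\perp$--walls. On the second part $f_\ell$ takes at most two values, by Lemma~\ref{lem:block}.
\end{proof}

\subsection{Level tracks}\label{sec:levels}

\begin{proof}[Proof of Theorem~\ref{thm:splitting}]
For $k\in\Z$, call a wall $K$ \emph{$k$--closed} if it is not null and $|h-k|>b$ on all of $Y_K$. By Proposition~\ref{prop:height}(3), a wall that is not null is $k$--closed as soon as $|h-k|>2b$ at one point of $Y_K$.

Delete from $\Sigma^{(1)}$ the edges dual to $k$--closed walls, and let $Z$ be a component of what remains. No $k$--closed wall cuts $Z$, and distinct components are separated by a $k$--closed wall. So for fixed $k$ the sets $\hull Z$ are pairwise disjoint.

The members of our system are the pairs $y=(k,Z)$ for which the carrier
\[
Y:=\{z\in Z\mid |h(z)-k|\leq2b\}
\]
is nonempty. The track of $y$ consists of the edges of $Z$ with $h\leq k$ at exactly one end. A $2$--cell containing such an edge has $|h-k|\leq b$ at all its vertices, so it lies in $Z$ and contains an even number of such edges. The group $G_2$ acts by $g(k,Z)=(k+h(g),gZ)$.

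We will use the following observation twice:
\begin{equation}\label{eq:gate}
\text{if the gate $z'$ of $z\in Y$ on a block $R$ has $|h(z')-k|>2b$, then a wall separates $Z$ from $R$.}
\end{equation}
Indeed, $z'\neq z$, and the first edge of a geodesic from $z'$ to $z$ leaves $R$. Its wall is not null, so it is $k$--closed and cuts neither $Z$ nor $R$.

\smallskip\noindent\emph{Tameness.} Suppose $\Delta(x,Y)\leq r$. For each $k$, only finitely many of the disjoint sets $\hull Z$ meet the $r$--ball about $x$. So it suffices to bound $|h(x)-k|$ in terms of $r$.

Follow a geodesic from $x$ to some $z_0\in Y$, stopping at the first vertex with $|h-k|\leq2b$. Each edge of this path that is not null is dual to a $k$--closed wall, which separates $x$ from $Z$. There are at most $r$ such edges. They divide the path into at most $r+1$ segments, each contained in a block. Along each of those edges, and each segment in a non-Euclidean block, $h$ changes by at most $b$.

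Consider a segment from $u$ to $u'$ in a Euclidean block $R_Q$. Either $u=x$, or the edge before $u$ is dual to a wall separating $x$ from $R_Q$. In both cases $d_Q(x,u)\leq\kappa$, by Lemma~\ref{lem:kappa}(1). Choose $z\in Y$ with $d_Q(x,z)\leq r$, and let $z'$ be its gate on $R_Q$.

If $|h(z')-k|\leq2b$, then $|h(u)-k|\leq b(r+\kappa+3)$, by Proposition~\ref{prop:height}(4). Otherwise \eqref{eq:gate} and Lemma~\ref{lem:kappa}(1) give $d_Q(z,z_0)\leq\kappa$. Then $d_Q(u,u')\leq d_Q(x,z_0)\leq r+\kappa$, so $|h(u)-h(u')|\leq b(r+\kappa+1)$. In either case:
\[
|h(u)-k|\leq|h(u')-k|+b(r+\kappa+3).
\]
Summing along the path bounds $|h(x)-k|$.

\smallskip\noindent\emph{Splitting.} Let $y=(0,Z)$ with $1\in Z$. Then $Z$ contains the block $R_P$. By \eqref{eq:gate}, the gate on $R_P$ of each $z\in Y$ has $|h|\leq2b$. By Proposition~\ref{prop:height}(2), $\pi_P(Y)$ lies in a bounded neighborhood of the hyperplane $H=\{\sum a_\ell\xi_\ell=0\}$ of $E_P$.

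By \eqref{eq:connected}, vertices whose alcoves are far from $H$ on the same side of $H$ lie on the same side of the track. A path in $R_P$ from $h<0$ to $h>0$ meets the track an odd number of times. So $y$ splits $P$ along $H$.
\end{proof}

\section{The cubulation theorems}\label{sec:theorems}

Section~\ref{sec:geometric} combines the two operations and derives the classification. Section~\ref{sec:special} proves virtual specialness and applies it to stable subgroups.

\subsection{Geometric actions}\label{sec:geometric}

\begin{theorem}\label{thm:framed}
Let $G\leq W$ be a finite index subgroup with a framing. Then $G$ has a tame straight system such that the action on the dual CAT(0) cube complex is proper and cocompact.
\end{theorem}
\begin{proof}
We build two systems. The first measures distance in the flats and the second measures the rest.

\smallskip\noindent\emph{The first system.} Distinct flats in the same $G_0$--orbit are transverse. To see this, suppose that $P$ commutes with $gPg^{-1}$ for some $g\in G_0$. Take generators $s,t$ of $P$ with $2<m_{st}<\infty$. They commute in $W/G_0$, so $(st)^2$ is a nontrivial torsion element of $G_0$, a contradiction.

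Given a flat $P$ and a frame direction $A$, take the system of Theorem~\ref{thm:splitting} and restrict it to a finite index subgroup $G'\leq G\cap G_0$. For each of the finitely many $G_0$--orbits of flats in turn, apply Theorem~\ref{thm:grating} to the pairs $(y,Q)$ such that $Q$ is in that orbit and $y$ is not straight at $Q$. By items (1) and (2) of that theorem, the result is tame and straight. By item (3), it still has a member splitting $P$ along a hyperplane of direction $A$.

Induce this system from $G'$ to $G$, by taking one translated copy for each coset. It stays tame, and it stays straight because the framing is $G$--equivariant. Let $\cY_1$ be the union of these systems over representatives of the finitely many $G$--orbits of pairs $(P,A)$. Write $n_1(x,x')$ for the number of its members separating $x$ from $x'$.

For any $x,x'$ and $P$, the displacement across one of the frame directions is at least a fixed multiple of $d_P(x,x')$, up to an additive constant. The members that split $P$ are permuted by the translations in $P\cap G$. So there is a constant $D$ such that, whenever $d_P(x,x')\geq D$, at least $d_P(x,x')/D$ members split $P$, separate $x$ from $x'$, and satisfy $d_P(x,Y)>2\kappa$.

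No member is counted in this way for two flats $P$ and $Q$. If $P\perp Q$, this follows from \eqref{eq:splitperp}. If $P\trans Q$, then $d_P(o_Q,Y)\leq\kappa$ and $d_Q(o_P,Y)\leq\kappa$, so $x$ would violate Lemma~\ref{lem:kappa}(3). Therefore:
\begin{equation}\label{eq:flatsum}
\sum_{P\,:\,d_P(x,x')\geq D}d_P(x,x')\leq D\,n_1(x,x').
\end{equation}

\smallskip\noindent\emph{The second system.} The walls $K$ of $\Sigma$, with carriers $Y_K$, form a system for $W$. It is tame, because every vertex of $\hull Y_K$ is adjacent to the hyperplane $K$ and $X$ is locally finite. The direction $A_P(K)$ is a hyperplane for a $P$--wall, the full space for a $P^\perp$--wall, and zero otherwise.

Pair $K$ with every flat $P$ for which it is a $P$--wall. Two such flats are transverse, since orthogonal flats intersect trivially. Let $\cY_2$ be the result of Theorem~\ref{thm:grating}, with the constant $D$ above. It is tame, and all its directions are zero or full, so it is straight. Let $n_2(x,x')$ count its members separating $x$ from $x'$.

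\smallskip\noindent\emph{Properness.} Let $K$ be a wall separating $x$ from $x'$. If no other wall equivalent to $K$ separates them, then the class of $K$ separates them. Otherwise a geodesic from $x$ to $x'$ meets both $Y_K$ and $Y_{K'}$ for some equivalent $K'\neq K$. By Theorem~\ref{thm:grating}(4), $K$ is then a $P$--wall for a flat with $d_P(x,x')\geq D$. Together with \eqref{eq:flatsum}, this gives:
\[
d(x,x')\leq n_2(x,x')+D\,n_1(x,x').
\]
Now apply Proposition~\ref{prop:criterion} to $\cY_1\sqcup\cY_2$.
\end{proof}

\begin{theorem}\label{thm:classification}
The following are equivalent:
\begin{enumerate}
\item $W$ acts properly and cocompactly on a CAT(0) cube complex.
\item $W$ is an HHG.
\item $W$ admits a coarsely equivariant coarse median.
\item Every flat of $W$ has type $\widetilde A_3$, $\widetilde B_n$, $\widetilde C_n$, or $\widetilde D_n$.
\end{enumerate}
\end{theorem}
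\begin{proof}
The equivalence of (2), (3), and (4) is \cite[Theorem~1.5]{CCTb}. As noted there, (1) implies (3), by pulling back the median of the cube complex.

Assume (4). The point group of each flat $P$ is a Weyl group of type $B_n$, $C_n$, or $D_n$, where $A_3=D_3$. In the standard coordinates it permutes the coordinate hyperplanes, and these are rational. The normalizer $P\times P^\perp$ acts on $E_P$ through $P$, so it preserves this set of directions. Making the choice for one flat in each conjugacy class and translating gives a framing for $W$. Theorem~\ref{thm:framed} gives (1).
\end{proof}

\subsection{Specialness}\label{sec:special}
We use two results about a group $G$ acting properly and cocompactly on a CAT(0) cube complex. A subset of $G$ is \emph{separable} if it is closed in the profinite topology.
\begin{itemize}
\item If the action is free, and the hyperplane stabilizers and the products of two stabilizers of crossing hyperplanes are separable, then the quotient has a finite special cover \cite[Theorem~9.19]{HW08}.
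\item If the action is virtually special, and two subgroups each act cocompactly on a convex subcomplex, then their product is separable \cite[Theorem~A.1]{Rey23}.
\end{itemize}
The second applies to $\cR$ acting on its Davis complex, whose $1$--skeleton is the Cayley graph of $\cR$.

\begin{theorem}\label{thm:special}
$W$ has a finite index subgroup that is the fundamental group of a compact special cube complex.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:framed} to $G_0$, with the framing given by the basic lines. The action is free, since $G_0$ is torsion-free. Each hyperplane comes from finitely many members, so its stabilizer contains the stabilizer of a member with finite index. It therefore suffices to show that $H_1H_2$ is separable in $G_0$ whenever $H_1$ and $H_2$ are the stabilizers of members $y_1$ and $y_2$, possibly equal.

Replacing all carriers by their $r$--neighborhoods keeps the system straight, and by Dilworth's Theorem it keeps it tame. So we may assume $1\in Y_1\cap Y_2$. If $A_Q(y_i)$ is the full space or the direction of a basic line, then every extra coordinate is unbounded in both directions on $Y_i$. Hence $Y_1$ and $Y_2$ are $C$--admissible for some $C\geq\kappa$. Proposition~\ref{prop:model} gives actions of $\cR$ on $Y_1^\circ$, $Y_2^\circ$, and $W^\circ=X^\circ$. They commute with $H_1$, $H_2$, and $G_0$, respectively.

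We claim that $H_i$ has finitely many orbits in $Y_i^\circ$. Each $\xi\in Y_i^\circ$ is uniformly close to some $x\in W$, so $d(x,\hull Y_i)$ is bounded. Every line coordinate of $\xi$ lies in the range of that coordinate on $Y_i$. Since $A_Q(y_i)$ is zero, full, or the direction of a line, this bounds $d_Q(x,Y_i)$ uniformly in $Q$. By tameness $d(x,Y_i)$ is bounded, and the claim follows.

Call a word in the colors \emph{readable} from a vertex of $Y_i^\circ$ if each letter is available when it is applied. Along a readable word the actions on $Y_i^\circ$ and $X^\circ$ agree. By \eqref{eq:available}, readability is preserved by reversing a word from its endpoint, cancelling a pair $cc$, and exchanging adjacent commuting letters. The last two moves take any word to every reduced word for the same element of $\cR$. So the set $B_i\subset\cR$ of elements represented by words readable from $1$ is convex in the Cayley graph.

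Let $H_i^+:=\{w\in B_i\mid 1\cdot w\in H_i\}$, where we regard $H_i\subset W$ as the orbit of the vertex $1$. This is a subgroup of $\cR$ that preserves $B_i$ under left multiplication. Two elements $w,w'\in B_i$ are in the same $H_i^+$--orbit when $1\cdot w$ and $1\cdot w'$ are in the same $H_i$--orbit. By the claim, $H_i^+$ acts cocompactly on $B_i$. Hence $H_1^+H_2^+$ is separable in $\cR$.

Since $\sigma$ is a homomorphism on $G_0$, it remains to show:
\[
H_1H_2=\{g\in G_0\mid\sigma(g)\in H_1^+H_2^+\}.
\]
For $g\in H_i$, a geodesic in $W$ from $1$ to $g$ lies in $\hull Y_i$, so $\sigma(g)\in H_i^+$. This gives one inclusion. Conversely, suppose $\sigma(g)=w_1w_2$ with $w_i\in H_i^+$, and set $g_i:=1\cdot w_i\in H_i$. Computing in $X^\circ$:
\[
g=1\cdot\sigma(g)=g_1\cdot w_2=g_1(1\cdot w_2)=g_1g_2.\qedhere
\]
\end{proof}

\begin{remark}
The proof uses that the frame directions are directions of walls. When $W$ has flats of type $\widetilde A_3$ or $\widetilde D_n$, we do not claim that the particular $W$--complex of Theorem~\ref{thm:classification} is virtually special.
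\end{remark}

\begin{corollary}\label{cor:stable}
Every Morse subgroup of $W$ has a finite index subgroup that is a virtual retract of $W$. A finitely generated subgroup of $W$ is stable if and only if it is purely loxodromic and has a finite index subgroup that is a virtual retract of $W$.
\end{corollary}
\begin{proof}
Let $G\leq W$ be the subgroup given by Theorem~\ref{thm:special}, and let $H$ be Morse. The orbits of $H\cap G$ in the universal cover of the special complex are combinatorially quasiconvex. So $H\cap G$ acts cocompactly on a convex subcomplex \cite[Theorem~H]{Hag08}, and canonical completion makes it a retract of a finite index subgroup of $G$ \cite[Section~6]{HW08}.

Stable subgroups are Morse, and virtual retracts are undistorted. The second statement now follows from the characterization of stable subgroups as the undistorted, purely loxodromic ones \cite[Section~5.3]{CCTa}.
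\end{proof}

\end{document}
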